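\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,amsfonts}
\usepackage{hyperref}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\cP{{\mathcal P}}
\def\tr{\mathrm{tr}\,}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{A Lukacs type characterization of stationary inverse-Wishart polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 60K35. Secondary: 60B20, 62E10.}
\keywords{Lukacs property, Wishart distribution, directed polymer, stationary measure, spherical function}

\begin{document}
\begin{abstract}
We classify the spatially homogeneous stationary measures with a finite first moment for the directed polymer with $d\times d$ inverse-Wishart disorder. First, we use a dual Lukacs transformation to construct a $d$-parameter family of such measures, of which a one-parameter subfamily was known. Second, we show that stationarity forces a Lukacs type constancy of regression, and that this property characterizes mixtures of our measures. Hence every slope vector in $\R^d$ carries exactly one ergodic stationary measure. Finally, for any ergodic initial condition with a finite first moment, the time averages converge to the stationary measure with the same slope, and the $d$ eigenvalues of the partition function grow at explicit rates.
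\end{abstract}
\maketitle

\section{Introduction}
Several models of statistical mechanics are solvable because of an independence property of the gamma distribution. Such properties usually have a converse, and one may hope that the converse determines the equilibria of the model. We carry out this plan for a model with matrix-valued disorder.

By the theorem of Lukacs \cite{Lukacs}, for independent positive non-degenerate $X$ and $Y$, the variables $U=X/(X+Y)$ and $V=X+Y$ are independent exactly when $X$ and $Y$ are gamma with a common scale. For Wishart matrices see Olkin and Rubin \cite{OR}. In the dual scheme of Bobecka and Weso\l owski \cite{BW} one starts from independent $U$ and $V$ and imposes conditions on $UV$ and $(1-U)V$. Szpojankowski and Weso\l owski \cite{SW} developed this scheme for free variables and the symmetrized product $V^{1/2}UV^{1/2}$. Their direct result rests on the fact that a beta matrix and an independent Wishart matrix combine into two independent Wishart matrices. For the converse they turn constancy of regressions into equations for generating functions.

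The same product defines the inverse-Wishart polymer of Arista, Bisi and O'Connell \cite{ABO}. Its partition functions are positive definite $d\times d$ matrices satisfying
\be\label{rec}
Z(n,m)=S^{1/2}\,W(n,m)\,S^{1/2},\qquad S=Z(n-1,m)+Z(n,m-1),
\ee
where the $W(n,m)$ are independent inverse Wishart matrices with parameter $p>\frac{d-1}2$. For $d=1$ this is the log-gamma polymer. Sepp\"al\"ainen \cite{Sep} derived its stationary measures from the Lukacs property. Uniqueness of ergodic stationary measures with a given slope for scalar polymers was studied by Janjigian and Rassoul-Agha \cite{JR}. The scalar theory relies on the recursion being linear and order preserving. For $d\ge2$ the map $S\mapsto S^{1/2}WS^{1/2}$ is neither.

For general $d$, a one-parameter family of stationary measures was predicted by Krajenbrink and Le Doussal \cite{KLD} and established by Barraquand and Ouyang \cite{BO}. It consists of Wishart and inverse Wishart random walks and exists only for $p>d-1$. The authors of \cite{BO} single out the classification of stationary measures as an important problem, link it to the unknown constants in the law of large numbers, and leave it open. They also remark that it is not clear how to use the matrix Lukacs theorem in this model.

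We solve the classification problem for spatially homogeneous measures with a finite first moment, for all $d$ and all $p>\frac{d-1}2$. As for $d=1$, where only ratios of partition functions can be stationary, configurations are considered up to the action of $GL_d$. Put
$$
a=\frac p2-\frac{d-1}4>0,\qquad \Sigma=\{s\in\R^d:\ a>s_1\ge\ldots\ge s_d>-a\}.
$$
We construct stationary measures $\nu_s$, $s\in\Sigma$ (Theorem \ref{direct}), and prove that all others in this class are mixtures of them (Theorem \ref{main}). The measures of \cite{BO} form a segment in $\Sigma$. We then show that the $\nu_s$ attract the time averages of all ergodic initial conditions with a finite first moment, and we compute the growth rate of every eigenvalue (Theorem \ref{conv}). We do not treat inhomogeneous initial conditions, such as the point source of \cite{ABO}, or the model on a strip.

Parts of the proof resemble the dual scheme of \cite{BW,SW}. One step of \eqref{rec} adjoins an independent Wishart matrix to the quotient of two neighbours, so it is a dual Lukacs transformation. This gives the direct result. For the converse we show that in a stationary state the backward step has constant regression. This yields a closed equation for one sequence of functions, which we solve. Spherical functions play a role loosely analogous to that of the free transforms of \cite{SW}. The constancy of regression is obtained by the entropy method, which for finite state spaces goes back to Holley \cite{Holley} and K\"unsch \cite{Kunsch}; see \cite{DLR} for parallel updates. The closed equation is solved by an extreme point argument in the manner of Choquet and Deny \cite{CD} and Furstenberg \cite{Fur}.

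Section 2 collects the tools. Sections 3 and 4 contain the direct and the converse result, and Section 5 is about convergence.

\section{Preliminaries}
Let $\cP$ be the cone of real positive definite $d\times d$ matrices, and let $|x|$ be the determinant of $x$. The group $G=GL_d(\R)$ acts on $\cP$ by $g\cdot x=gxg^T$, and the stabilizer of $I$ is $K=O(d)$. We write $dx$ for the invariant measure $|x|^{-(d+1)/2}\prod_{i\le j}dx_{ij}$, and all densities refer to it. A function of several matrices is \emph{invariant} if it is unchanged by the simultaneous action of $G$.

The matrix $W$ is inverse Wishart with parameter $p$ if $W^{-1}$ has the Wishart density $\Gamma_d(p)^{-1}|x|^pe^{-\tr x}$. The law of $W$ is $K$-invariant, and $1/W_{11}$ is gamma with shape $p-\frac{d-1}2=2a$; see \cite[Ch.~3]{Muir}. The digamma function is denoted by $\psi$.

Let $\ell_1(x,y)\ge\ldots\ge\ell_d(x,y)$ be the logarithms of the eigenvalues of $x^{-1}y$. Then $\delta=\max_i|\ell_i|$ is an invariant metric with compact balls. We also use
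$$
H(x,y)=\log\frac{|x+y|}{|x|^{1/2}|y|^{1/2}}=\sum_i\log\Big(2\cosh\frac{\ell_i(x,y)}2\Big),\qquad \frac\delta2\le H\le d(\delta+1).
$$
The sum $\ell_1+\ldots+\ell_k$ is the logarithm of the largest ratio of the quadratic forms $\wedge^ky$ and $\wedge^kx$. Therefore, for $b_1\ge\ldots\ge b_d\ge0$, the function $S_b=\sum_ib_i\ell_i$ satisfies
\be\label{subadd}
S_b(x,z)\le S_b(x,y)+S_b(y,z).
\ee

Next we recall spherical functions. Let $|x|_i$ be the $i$th leading principal minor, with $|x|_0=1$. For $s\in\R^d$ put
$$
\Delta_s(x)=\prod_{i=1}^d\Big(\frac{|x|_i}{|x|_{i-1}}\Big)^{s_i},\qquad \varphi_s(x)=\int_K\Delta_{s+\rho}(o\cdot x)\,do,\qquad\rho_i=\frac{2i-d-1}4.
$$
For lower triangular $\tau$ we have $\Delta_s(\tau\cdot x)=\Delta_s(\tau\cdot I)\Delta_s(x)$. For $r\in\cP$ define $M_rf(y)=\int_Kf(y^{1/2}o\cdot r)\,do$. An invariant kernel $A\ge0$ acts on functions by
\be\label{kern}
Af(y)=\int A(y,z)f(z)\,dz=\int A(I,r)\,M_rf(y)\,dr.
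\ee
We use the following classical facts. The first three are in \cite[Ch.~VII, XIV]{FK}. The last is due to Furstenberg \cite{Fur} and Karpelevich \cite{Kar}.
\begin{itemize}
\item[(F1)] Non-negative invariant kernels commute.
\item[(F2)] $M_r\varphi_s=\varphi_s(r)\varphi_s$ and $\varphi_s(x^{-1})=\varphi_{-s}(x)$. Moreover $\varphi_s=\varphi_{s'}$ iff $s'$ is a permutation of $s$.
\item[(F3)] The integral $c(s)=\int|x|^{p/2}e^{-\tr x}\varphi_s(x)\,dx$ equals $\pi^{d(d-1)/4}\prod_i\Gamma(a+s_i)$ if all $s_i>-a$, and is infinite otherwise.
\item[(F4)] If $\varphi$ is positive, continuous and $K$-invariant, and $M_r\varphi=\varphi(r)\varphi$ for all $r$, then $\varphi=\varphi_s$ for some $s\in\R^d$.
\end{itemize}
The invariant function $\Phi_s(x,y)=\varphi_s(x^{-1/2}yx^{-1/2})$ satisfies $\Phi_s(x,y)=\Phi_{-s}(y,x)$. By \eqref{kern} and (F2),
\be\label{mean}
\int A(y,z)\,\Phi_s(x,z)\,dz=\Phi_s(x,y)\int A(I,r)\,\varphi_s(r)\,dr.
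\ee

The \emph{shape law} of a random family $(Z_j)$ in $\cP$ is the restriction of its law to invariant Borel sets. For $d=1$ it is the joint law of the ratios $Z_j/Z_0$. Every shape law has exactly one \emph{normalized version}, in which $Z_0=I$ and the law is $K$-invariant. To obtain it, act by $oZ_0^{-1/2}$ with an independent uniform $o\in K$. Convergence of shape laws means weak convergence of these versions.

The group $G$ is unimodular, so its Haar measure can be scaled to satisfy $\int_GF(g\cdot x)\,dg=\int F(y)\,dy$ for all $x$. A finite family $Z$ has \emph{shape density} $f$ if $f$ is invariant and
\be\label{shape}
\E\int_GF(g\cdot Z)\,dg=\int F(z)f(z)\,dz\qquad\mbox{for all }F\ge0.
\ee
The left side defines a $G$-invariant $\sigma$-finite measure. Stationary measures are presented in this form in \cite{BO}.

\begin{lemma}\label{dens}
\begin{itemize}
\item[(i)] Let $Z$ have shape density $f$, let $F\ge0$ be invariant, and fix any index $j$. Then $\E F(Z)$ is the integral of $Ff$ over the other coordinates, with $z_j=I$. Conversely, an invariant $f\ge0$ which has integral $1$ on one slice $z_j=I$ is a shape density.
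\item[(ii)] Deleting a variable integrates it out of the shape density. Adjoining a variable with an invariant conditional density multiplies the shape density by that density.
\item[(iii)] If $Z$ has shape density $f$ and $\tilde f$ is another shape density, then $\log(f/\tilde f)(Z)$ has an integrable negative part and a non-negative mean. The mean is zero only if $f=\tilde f$ a.e.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), apply \eqref{shape} to $F(z)\chi(z_j)$, where $\chi$ is a probability density, and use invariance. For the converse, put $Z_j=I$, give the other coordinates the density $f$, and substitute $z\mapsto g\cdot z$ in \eqref{shape}. Part (ii) is immediate from \eqref{shape}. Part (iii) is the usual inequality for relative entropy on a slice $z_j=I$.
\end{proof}

We run \eqref{rec} in the half-plane $n+m\ge1$, from an initial condition $X_j=Z(j,-j)$, $j\in\Z$, independent of the disorder. Put $X^t_j=Z(j+t,-j)$. We call $Y=X^1$ the \emph{update} of $X=X^0$. Given $X$, the $Y_j$ are independent with densities $T(X_j,X_{j+1};\cdot)$, where
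$$
T(x,x';y)=\Gamma_d(p)^{-1}\,|(x+x')y^{-1}|^p\,e^{-\tr (x+x')y^{-1}}.
$$
This kernel is invariant, so the shape law of $X$ determines that of $Y$.

A shape law on $\cP^\Z$ is \emph{stationary} if the update preserves it, and \emph{homogeneous} if the shift $j\mapsto j+1$ preserves it. A homogeneous shape law is \emph{ergodic} if it is ergodic for the shift, and \emph{integrable} if $\E\,\delta(X_0,X_1)<\infty$. Writing $W_j$ for the weight that produces $Y_j$, we have
\be\label{step}
\delta(X_j,Y_j),\ \delta(X_{j+1},Y_j)\ \le\ \delta(X_j,X_{j+1})+\log2+\delta(I,W_j).
\ee
Hence the update preserves homogeneity and integrability. For a homogeneous integrable law, \eqref{subadd} and Kingman's theorem show that the \emph{slope}
$$
\gamma_i=\lim_{n\to\infty}\frac1n\,\ell_i(X_0,X_n),\qquad i=1,\ldots,d,
$$
exists a.s.\ and in $L^1$. It is non-random in the ergodic case. By \eqref{step}, the update does not change it.

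\section{Dual Lukacs transformations and stationary measures}
Introduce the invariant kernels
\begin{align*}
k(x,y)&=|xy^{-1}|^{p/2}e^{-\tr xy^{-1}},\qquad B(x,x')=\Gamma_d(p)\,e^{-pH(x,x')},\\
T^*(y,y';x)&=\Gamma_d(p)^{-1}\,|x(y^{-1}+y'^{-1})|^p\,e^{-\tr x(y^{-1}+y'^{-1})}.
\end{align*}
Note that $T^*(y,y';\cdot)$ is a Wishart probability density. Direct multiplication, with $|y^{-1}+y'^{-1}|=|y+y'|/(|y||y'|)$, gives
\begin{align}
B(x,x')\,T(x,x';y)&=k(x,y)\,k(x',y),\label{L1}\\
B(y,y')\,T^*(y,y';x)&=k(x,y)\,k(x,y').\label{L2}
\end{align}
Identity \eqref{L1} is the dual Lukacs property. On its left side the quotient of $x$ by $x+x'$ has a matrix beta weight, and $(x+x')^{1/2}y^{-1}(x+x')^{1/2}$ is an independent Wishart matrix. On its right side $x$ and $x'$ have independent Wishart weights with scale $y$. Identity \eqref{L2} is the same property for the inverses. Both hold even when these weights have infinite mass.

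By \eqref{mean}, (F2) and (F3),
\be\label{eig}
\int k(x,y)\Phi_s(z,x)\,dx=c(s)\Phi_s(z,y),\qquad\int k(x,y)\Phi_s(z,y)\,dy=c(-s)\Phi_s(z,x).
\ee
Since $B(x,x')=\int k(x,y)k(x',y)\,dy$, it follows that
\be\label{lam}
B\varphi_s=\lambda(s)\varphi_s,\qquad\lambda(s)=c(s)c(-s).
\ee
The number $\lambda(s)$ is finite iff all $|s_i|<a$.

Fix $s\in\Sigma$. Let $L_j$, $j\in\Z$, be independent lower triangular matrices with positive diagonal such that $L_jL_j^T$ has the density $\lambda(s)^{-1}B(I,x)\Delta_{s+\rho}(x)$. Define $\tau_j$ by $\tau_0=I$ and $\tau_j=\tau_{j-1}L_j$. Let $\nu_s$ be the shape law of the walk $X_j=\tau_j\tau_j^T$.

\begin{theorem}\label{direct}
For every $s\in\Sigma$ the law $\nu_s$ is homogeneous, ergodic, integrable and stationary. Its slope is
\be\label{slope}
\gamma_i(s)=\psi(a+s_i)-\psi(a-s_i),\qquad i=1,\ldots,d,
\ee
and $(X_0,\ldots,X_n)$ has the shape density
\be\label{fs}
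\lambda(s)^{-n}\,\Phi_s(x_0,x_n)\prod_{j=0}^{n-1}B(x_j,x_{j+1}).
\ee
If the polymer starts from $\nu_s$, then its values $z_0,\ldots,z_N$ along any down-right lattice path in $\{n+m\ge0\}$ have the shape density
\be\label{path}
\Phi_s(z_0,z_N)\prod_{\text{step }l\text{ right}}\frac{k(z_{l-1},z_l)}{c(-s)}\prod_{\text{step }l\text{ down}}\frac{k(z_l,z_{l-1})}{c(s)}.
\ee
\end{theorem}

\begin{proof}
Shifting the sequence $(L_j)$ shifts $(X_j)$, up to the action of one element of $G$. So $\nu_s$ is homogeneous and ergodic. The density of $(X_1,\ldots,X_n)$ is $\lambda(s)^{-n}\Delta_{s+\rho}(x_n)\prod_jB(x_j,x_{j+1})$, with $x_0=I$. A uniform rotation replaces $\Delta_{s+\rho}$ by $\varphi_s$, which gives \eqref{fs}.

The kernel $e^{\varepsilon H}B$ is a multiple of the kernel $B$ with parameter $p-\varepsilon$. By \eqref{lam}, $\E\,e^{\varepsilon H(X_0,X_1)}<\infty$ for small $\varepsilon>0$, so $\nu_s$ is integrable. The Lyapunov exponents of a product of i.i.d.\ triangular matrices with integrable $\log\|L_j^{\pm1}\|$ are the means of the logarithms of the moduli of the diagonal entries \cite{Hen}. Here $\E\log(L_1)_{ii}^2=\partial_{s_i}\log\lambda(s)$, and \eqref{slope} follows.

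We prove \eqref{path} by local flips, as in \cite{BO}. By \eqref{fs} and \eqref{L1}, it holds for the zigzag $X_0,Y_0,X_1,\ldots,Y_{n-1},X_n$ and for its shifts. Suppose it holds for a path which passes through $(n-1,m)$, $(n-1,m-1)$, $(n,m-1)$, with values $z,x,z'$. The variable $x$ enters only through $k(x,z)k(x,z')$, whose integral is $B(z,z')$ by \eqref{L2}. The weight $W(n,m)$ is independent of the values on the path. Adjoining $y=Z(n,m)$ therefore turns $B(z,z')$ into $B(z,z')T(z,z';y)=k(z,y)k(z',y)$. So \eqref{path} holds for the path through $(n,m)$.

Every path with both ends on $\{n+m=0\}$ is reached from a zigzag by such flips. Any other path is a part of one of these, and by \eqref{eig} the form \eqref{path} is preserved when an end point is integrated out.

Finally, apply \eqref{path} to a zigzag between the lines $n+m=1$ and $n+m=2$, and integrate out the values on the second line. This gives \eqref{fs} for $Y$, so $\nu_s$ is stationary.
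\end{proof}

For $s=(u,\ldots,u)-\rho$ we have $\Phi_s(x,y)=|y|^u|x|^{-u}$. Then \eqref{path} is a random walk with inverse Wishart steps of parameter $\frac p2-u$ and Wishart steps of parameter $\frac p2+u$. These are the measures of \cite{BO}, and the condition $s\in\Sigma$ becomes their condition $\frac p2\pm u>\frac{d-1}2$.

Since $\varphi_{s+(u,\ldots,u)}(x)=|x|^u\varphi_s(x)$, formula \eqref{path} for a single step to the right shows that under $\nu_s$
\be\label{vel}
\E\log\frac{|Y_0|}{|X_0|}=-\sum_i\psi(a-s_i).
\ee

\section{Characterization of stationary measures}
The next theorem is our main result. It is the converse to Theorem \ref{direct}, and it also excludes solutions that are periodic in time without being stationary.

\begin{theorem}\label{main}
Let $X$ have a homogeneous and integrable shape law $\nu$. Assume that $X^N$ has the shape law $\nu$ for some $N\ge1$. Then there is a unique probability measure $\varpi$ on $\Sigma$ such that
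$$
\nu=\int_\Sigma\nu_s\,\varpi(ds).
$$
\end{theorem}

The proof reduces the problem to the equation solved in the following lemma.

\begin{lemma}\label{CD}
Let $\eta_n$, $n\ge0$, be non-negative $K$-invariant Borel functions on $\cP$ with $\eta_0(I)=1$ and $\eta_n=B\eta_{n+1}$ for all $n$. Then $\eta_n=\int_\Sigma\lambda(s)^{-n}\varphi_s\,\varpi(ds)$ for some probability measure $\varpi$ on $\Sigma$.
\end{lemma}

\begin{proof}
From the definition of $B$ we get $B(y',z)\le e^{2dp\,\delta(y,y')}B(y,z)$. So every function $\xi=Bf$ with $f\ge0$ satisfies
\be\label{harn}
\xi(y')\le e^{2dp\,\delta(y,y')}\,\xi(y).
\ee
In particular, all $\eta_n$ are finite and continuous.

Let $\mathcal C$ be the convex set of sequences $(\xi_n)_{n\ge0}$ of non-negative $K$-invariant functions which satisfy \eqref{harn}, $\xi_n\ge B\xi_{n+1}$ and $\xi_0(I)\le1$. These conditions imply $\xi_n(I)\le C^n$ for a constant $C$. By the Arzel\`a--Ascoli theorem and Fatou's lemma, $\mathcal C$ is compact and metrizable for locally uniform convergence. By Choquet's theorem, $(\eta_n)$ is the barycentre of a probability measure on the extreme points of $\mathcal C$. The inequalities $\xi_n\ge B\xi_{n+1}$ and $\xi_0(I)\le1$ are equalities for $(\eta_n)$, and the functions involved are continuous. Hence they are equalities for almost every extreme point. Fix such a point $\xi$.

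For an invariant Borel set $A\subset\cP^2$ put $\xi^A_n=(B\mathbf 1_A)\xi_{n+1}$. By (F1), $\xi^A_n=B\xi^A_{n+1}$, so $\xi^A_n$ satisfies \eqref{harn}. Since $\xi=\xi^A+\xi^{A^c}$ and $\xi$ is extreme, $\xi^A=\xi^A_0(I)\,\xi$. In view of \eqref{kern}, this says that
$$
\int_DB(I,r)\,M_r\xi_{n+1}(y)\,dr=\xi_n(y)\int_DB(I,r)\,\xi_1(r)\,dr
$$
for every $K$-invariant Borel set $D$. The integrands are continuous and $K$-invariant in $r$, so
$$
M_r\xi_{n+1}(y)=\xi_1(r)\,\xi_n(y)\qquad\mbox{for all }r,\,y,\,n.
$$
Taking $r=I$ gives $\xi_{n+1}=\xi_1(I)\xi_n$, and then $M_r\xi_0=\xi_0(r)\xi_0$. By (F4), $\xi_0=\varphi_s$ with $s_1\ge\ldots\ge s_d$ real. Now $\xi_0=B\xi_1$ reads $\xi_1(I)\lambda(s)=1$. Thus $s\in\Sigma$ and $\xi_n=\lambda(s)^{-n}\varphi_s$. This sequence depends on $s\in\Sigma$ continuously and injectively, so the Choquet measure is the image of a Borel probability measure on $\Sigma$.
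\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1. Densities and free energy.} The update of any sequence $X$ has on $(Y_0,\ldots,Y_n)$ the shape density
$$
\E\int_G\ \prod_{j=0}^nT(g\cdot X_j,g\cdot X_{j+1};y_j)\,dg.
$$
This function is strictly positive. It is at most $(\sup T)^n$, because $T$ is bounded and the first factor has integral $1$ over $G$. By assumption, each of $X^0,\ldots,X^N$ has the shape law of an update. So $(X^t_0,\ldots,X^t_n)$ has a shape density $f^t_n$ with $0<f^t_n\le(\sup T)^n$. Put
$$
R^t_n(x)=\frac{f^t_n(x)}{\prod_{j=0}^{n-1}B(x_j,x_{j+1})},\qquad F^t_n=\E\log R^t_n(X^t_0,\ldots,X^t_n).
$$

The matrix beta integral $\int|x|^{d/2}|I+x|^{-d}dx$ is finite. Let $q$ be the multiple of $e^{-dH}$ for which $\int q(x,y)\,dy=1$. Lemma \ref{dens}(iii) with $\tilde f=\prod_jq(x_j,x_{j+1})$ bounds $\E\log f^t_n$ from below by a multiple of $n$, because $H(X^t_0,X^t_1)$ is integrable. Consequently all these logarithms are integrable, and
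\be\label{Fbound}
|F^t_n|\le Cn,\qquad F^N_n=F^0_n.
\ee

\emph{Step 2. Entropy balance.} Fix $t<N$, and write $X$, $Y$ for $X^t$, $X^{t+1}$. By \eqref{L1}, the shape density of $(X_0,\ldots,X_{n+1},Y_0,\ldots,Y_n)$ is
\be\label{fwd}
P_n=R^t_{n+1}(x)\prod_{j=0}^nk(x_j,y_j)\,k(x_{j+1},y_j).
\ee
We compare it with the shape density in which the $x_j$ are generated from the $y_j$:
$$
P^*_n=f^{t+1}_n(y)\,q(y_0,x_0)\,q(y_n,x_{n+1})\prod_{j=1}^nT^*(y_{j-1},y_j;x_j).
$$
By \eqref{L2}, all interior factors cancel in the quotient:
$$
\frac{P_n}{P_n^*}=\frac{R^t_{n+1}(x)}{R^{t+1}_n(y)}\cdot\frac{k(x_0,y_0)}{q(y_0,x_0)}\cdot\frac{k(x_{n+1},y_n)}{q(y_n,x_{n+1})}.
$$
The logarithms of the last two factors are integrable. This follows from \eqref{step} and from
$$
\tr X_jY_j^{-1}+\tr X_{j+1}Y_j^{-1}=\tr W_j^{-1}.
$$
By homogeneity, their means do not depend on $n$. Hence there are finite constants $C_t$ such that
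$$
0\le D^t_n:=\E\log(P_n/P^*_n)=F^t_{n+1}-F^{t+1}_n+C_t.
$$
Add these relations for $t=0,\ldots,N-1$, using the index $n+N-1-t$ at time $t$. We obtain
$$
D^0_{n+N-1}\le F^0_{n+N}-F^0_n+\sum_tC_t.
$$
Now sum over $n=0,N,\ldots,(l-1)N$. By \eqref{Fbound},
\be\label{lin}
\sum_{i=1}^lD^0_{iN-1}=O(l)\qquad\mbox{as }l\to\infty.
\ee

\emph{Step 3. Constancy of the backward regression.} From now on $t=0$. Fix $m\ge1$, and write the shape density of $(X_1,\ldots,X_m,Y_0,\ldots,Y_m)$ as
$$
\Lambda_m(x,y)\,f^1_m(y)\prod_{j=1}^mT^*(y_{j-1},y_j;x_j).
$$
This defines an invariant function $\Lambda_m$. For a.e.\ $y$, the integral of $\Lambda_m\prod_jT^*$ over $x$ equals $1$. By Lemma \ref{dens}(iii), $\kappa_m=\E\log\Lambda_m\in[0,\infty]$.

For $0\le i<\lfloor n/m\rfloor$, let $\Lambda^{(i)}$ be $\Lambda_m$ evaluated at $x_{im+1},\ldots,x_{im+m}$ and $y_{im},\ldots,y_{im+m}$. These blocks contain disjoint sets of $x$-variables. So $P^*_n\prod_i\Lambda^{(i)}$ integrates over $x$ to $f^1_n(y)$, and it is a shape density. Compare it with $P_n$ by Lemma \ref{dens}(iii). Since $\log(P_n/P_n^*)$ is integrable and each $\log\Lambda^{(i)}$ has an integrable negative part, homogeneity gives
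$$
\lfloor n/m\rfloor\,\kappa_m\le D^0_n.
$$
If $\kappa_m>0$, the sum in \eqref{lin} grows at least like $l^2$. Therefore $\kappa_m=0$, and $\Lambda_m=1$ a.e.

In other words, given $Y$, the matrices
$$
(Y_{j-1}^{-1}+Y_j^{-1})^{1/2}\,X_j\,(Y_{j-1}^{-1}+Y_j^{-1})^{1/2}
$$
are independent and Wishart with parameter $p$. All their regressions on $Y$ are constant.

\emph{Step 4. A closed equation.} Let $m\ge2$. By Step 3 and \eqref{L2}, the shape density of $(X_1,\ldots,X_m,Y_0,\ldots,Y_m)$ is
$$
R^1_m(y)\,k(x_1,y_0)\,k(x_m,y_m)\prod_{j=1}^{m-1}k(x_j,y_j)\,k(x_{j+1},y_j).
$$
Integrate out $y_0$ and $y_m$, and compare with \eqref{fwd}. The product cancels, and for a.e.\ $x$ and $y_1,\ldots,y_{m-1}$ we get
$$
R^0_{m-1}(x_1,\ldots,x_m)=\iint R^1_m(y_0,\ldots,y_m)\,k(x_1,y_0)\,k(x_m,y_m)\,dy_0\,dy_m.
$$
The right side does not involve $x_2,\ldots,x_{m-1}$. Hence, for every $n\ge1$,
\be\label{gibbs}
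f^0_n(x_0,\ldots,x_n)=h_n(x_0,x_n)\prod_{j=0}^{n-1}B(x_j,x_{j+1})\qquad\mbox{a.e.}
\ee
We may take $h_n$ invariant, by defining it as the average of $R^0_n$ over the interior variables with the weights $q(x_0,x_j)$.

Integrating $f^0_{n+1}$ over its last variable gives $f^0_n$. Thus $h_n(x,y)=\int B(y,z)h_{n+1}(x,z)\,dz$ a.e. By invariance, this holds for $x=I$ and a.e.\ $y$. Define
$$
\eta_n(y)=\int B(y,z)\,h_{n+1}(I,z)\,dz,\qquad n\ge0.
$$
Then $\eta_n=h_n(I,\cdot)$ a.e.\ for $n\ge1$, so $\eta_n=B\eta_{n+1}$ everywhere. Also $\eta_0(I)=\int f^0_1(I,z)\,dz=1$. Lemma \ref{CD} yields $h_n=\int\lambda(s)^{-n}\Phi_s\,\varpi(ds)$ a.e. By \eqref{gibbs} and \eqref{fs}, $\nu=\int\nu_s\,\varpi(ds)$.

Finally, $u\mapsto\psi(a+u)-\psi(a-u)$ is an increasing bijection from $(-a,a)$ onto $\R$. By \eqref{slope}, the law of the slope under $\nu$ determines $\varpi$.
\end{proof}

Theorems \ref{direct} and \ref{main} together give the classification.

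\begin{corollary}
A homogeneous integrable shape law is stationary if and only if it is a mixture of the laws $\nu_s$. For every $\gamma_1\ge\ldots\ge\gamma_d$ there is exactly one ergodic, integrable, stationary shape law with slope $\gamma$. It is $\nu_s$, where $s$ solves \eqref{slope}.
\end{corollary}
\begin{proof}
The first claim restates the two theorems. An ergodic law has a non-random slope, so its mixing measure is a point mass.
\end{proof}

\section{Convergence to equilibrium and the free energy}
We now start the polymer out of equilibrium. By Theorem \ref{main}, limits of time averages will be mixtures of the $\nu_s$. We exclude non-trivial mixtures by showing that they would grow too fast.

\begin{theorem}\label{conv}
Let $X$ have a homogeneous, ergodic and integrable shape law with slope $\gamma$, and let $s\in\Sigma$ solve \eqref{slope}. Then:
\begin{itemize}
\item[(i)] The average $\bar\nu_t$ of the shape laws of $X^0,\ldots,X^{t-1}$ converges to $\nu_s$ as $t\to\infty$.
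\item[(ii)] As $n+m\to\infty$ with $n,m\ge0$, we have in $L^1$
$$
\log\frac{|Z(n,m)|}{|Z(0,0)|}=-n\sum_i\psi(a-s_i)-m\sum_i\psi(a+s_i)+o(n+m).
$$
\item[(iii)] For each $i$, $\frac1t\,\ell_i(I,Z(t,0))\to-\psi(a-s_i)$ in probability.
\end{itemize}
\end{theorem}

\begin{proof}
Define $V:\R\to\R$ by $V(\psi(a+u)-\psi(a-u))=-\psi(a-u)$ for $|u|<a$. At this point its derivative is
$$
\frac{\psi'(a-u)}{\psi'(a+u)+\psi'(a-u)},
$$
which lies in $(0,1)$ and increases strictly with $u$. So $V$ is increasing and strictly convex. Put
$$
v=\sum_iV(\gamma_i),\qquad U_t=\frac1t\log\frac{|X^t_0|}{|X_0|}.
$$

\emph{Step 1. Upper bound.} Let $\sigma_j=X_j^{1/2}o_j$, where the $o_j\in K$ are uniform and independent of everything else. The law of the sequence $(\sigma_{j-1}^{-1}\sigma_j)_j$ depends only on the shape law of $X$. Hence this sequence is stationary, and the logarithms of the norms of its terms and of their inverses are integrable. The Oseledets theorem \cite{Ose} gives a random basis $e_1,\ldots,e_d$, independent of the disorder, such that a.s.
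$$
\lim_{j\to+\infty}\frac1j\log e_i^TX_je_i=\gamma_i.
$$

Fix $i$ and put $\zeta^t_j=e_i^TX^t_je_i$. By \eqref{rec},
$$
\zeta^{t+1}_j=(\zeta^t_j+\zeta^t_{j+1})\,\omega^t_j,\qquad\omega^t_j=w^TWw,
$$
where $W$ is the new weight and $w$ is a unit vector determined by the past. The law of $W$ is $K$-invariant. So the $\omega^t_j$ are independent inverse gamma variables with shape $2a$, and they are independent of the initial data. Thus $\zeta$ is a scalar polymer with the same value of $a$.

Take $u\in(s_i,a)$. Let $\tilde\zeta$ be the scalar polymer with the same weights $\omega$, started from an independent copy of the scalar law $\nu_u$. Its slope exceeds $\gamma_i$, so $\zeta^0_j\le C\tilde\zeta^0_j$ for all $j\ge0$, with a finite random $C$. By linearity, $\zeta^t_0\le C\tilde\zeta^t_0$ for all $t$. By \eqref{path} with $d=1$, the ratios $\tilde\zeta^{t+1}_0/\tilde\zeta^t_0$ are i.i.d., and their logarithms have mean $-\psi(a-u)$. Letting $u\downarrow s_i$, we obtain
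\be\label{diag}
\limsup_{t\to\infty}\frac1t\log e_i^TX^t_0e_i\le V(\gamma_i)\qquad\mbox{a.s.}
\ee
Hadamard's inequality in the basis $(e_i)$ now gives $\limsup U_t\le v$ a.s.

The positive parts of $U_t$ are uniformly integrable. Indeed, $S^{1/2}WS^{1/2}\le\|W\|S$, so
$$
U_t\le\frac dt\Big(\sum_{j=0}^{t-1}\delta(X_j,X_{j+1})+\log Q_t\Big),
$$
where $Q_t$ is a sum of $2^t$ products, each of $t$ independent copies of $\|W\|$. The first term is an average of identically distributed integrable variables. For the second, take $0<\varepsilon<\min(1,2a)$ and use $\E\,Q_t^\varepsilon\le(2\,\E\|W\|^\varepsilon)^t$, where $\E\|W\|^\varepsilon<\infty$. Therefore
\be\label{up}
\E\,(U_t-v)^+\to0.
\ee

\emph{Step 2. Limit points.} Let $J(x,y)=\log(|x+y|/|x|)=\sum_i\log(1+e^{\ell_i(x,y)})$, and write $\bar\E_t$ for the mean under $\bar\nu_t$. By \eqref{rec},
\be\label{UJ}
\E\,U_t=\bar\E_tJ(X_0,X_1)+\E\log|W|.
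\ee
We have $H=J-\frac12\sum_i\ell_i$, and $\bar\E_t\sum_i\ell_i(X_0,X_1)=\sum_i\gamma_i$ because the slope is conserved. By \eqref{up}, $\bar\E_tH(X_0,X_1)$ is bounded. So the homogeneous laws $\bar\nu_t$ are tight.

Let $\bar\nu$ be their limit along a subsequence, with mean $\bar\E$. It is homogeneous, and it is integrable by Fatou's lemma. The update is continuous for weak convergence, and it changes $\bar\nu_t$ by $O(1/t)$ in total variation. Hence $\bar\nu$ is stationary. By Theorem \ref{main}, $\bar\nu=\int\nu_{s'}\,\varpi(ds')$. By \eqref{vel},
\be\label{mix}
\bar\E J(X_0,X_1)+\E\log|W|=\int\sum_iV(\gamma_i(s'))\,\varpi(ds').
\ee

\emph{Step 3. Lower bound.} Put $b_i=V'(\gamma_i)$, so that $1>b_1\ge\ldots\ge b_d>0$. Then $J\ge S_b$. By \eqref{subadd}, the continuous invariant function
$$
\Psi_n=\sum_{j=0}^{n-1}J(X_j,X_{j+1})-S_b(X_0,X_n)
$$
is non-negative. Conservation of the slope and \eqref{subadd} give $\bar\E_tS_b(X_0,X_n)\ge n\sum_ib_i\gamma_i$. Hence, along the subsequence,
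$$
\liminf\bar\E_tJ(X_0,X_1)-\sum_ib_i\gamma_i\ \ge\ \frac1n\liminf\bar\E_t\Psi_n\ \ge\ \frac1n\,\bar\E\,\Psi_n.
$$
As $n\to\infty$, the right side tends to $\bar\E J(X_0,X_1)-\int\sum_ib_i\gamma_i(s')\,\varpi(ds')$. Together with \eqref{UJ} and \eqref{mix}, this yields
$$
\liminf\E\,U_t\ \ge\ \int\sum_i\Big[V(\gamma_i(s'))-V'(\gamma_i)\big(\gamma_i(s')-\gamma_i\big)\Big]\,\varpi(ds').
$$
By strict convexity, the integrand is at least $v$, with equality only at $s'=s$. By \eqref{up}, the left side is at most $v$. So $\varpi$ is the point mass at $s$, and $\E\,U_t\to v$ along the subsequence. Every subsequence contains a convergent one, so (i) holds and $\E\,U_t\to v$. In view of \eqref{up}, $U_t\to v$ in $L^1$.

\emph{Step 4. Parts (ii) and (iii).} We have $Z(n,m)=X^{n+m}_{-m}$. By homogeneity, $\log(|X^{n+m}_{-m}|/|X_{-m}|)$ has the law of $(n+m)U_{n+m}$. By the ergodic theorem, $\log(|X_{-m}|/|X_0|)=-m\sum_i\gamma_i+o(n+m)$ in $L^1$. Adding the two terms gives (ii).

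Let $A_t$ be the matrix with entries $e^{-t(V(\gamma_i)+V(\gamma_j))/2}\,e_i^TX^t_0e_j$. By \eqref{diag}, $\tr A_t\le e^{o(t)}$ a.s. Since $U_t\to v$, we have $|A_t|=e^{o(t)}$ in probability. So all eigenvalues of $A_t$ are $e^{o(t)}$ in probability. The basis does not depend on $t$, and (iii) follows from the min-max principle.
\end{proof}

For example, the flat initial condition $X_j\equiv I$ has slope $0$, so its time averages converge to $\nu_0$. For $d\ge2$ this limit is not one of the Wishart random walks of \cite{KLD,BO}, since $0$ is not of the form $(u,\ldots,u)-\rho$.

\end{document}
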